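# Invading solutions of bistable and KPP equations are classified by measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension, the entire solutions of $u_t=\Delta u+f(u)$ in which $1$ invades $0$. For unbalanced bistable $f$ they correspond to the finite measures on the unit sphere. This classifies all bistable transition fronts and all monotone travelling waves in $\mathbb R^N$. For KPP $f$, concave or not, all entire solutions $0<u<1$ are of this kind, and they correspond to the finite measures on the closed unit ball. In both cases the correspondence is an explicit homeomorphism that linearizes the flow. The conjectures of Hamel and Rossi on KPP transition fronts follow.

## 1. Introduction

We study entire solutions $0<u<1$ of
$$u_t=\Delta u+f(u),\qquad (t,x)\in\mathbb R\times\mathbb R^N,\quad N\ge1.\tag{1}$$
We assume $f(0)=f(1)=0$, $f'(1)<0$, and one of the following.

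**(K)** $f\in C^2([0,1])$ and $0<f(s)\le f'(0)s$ on $(0,1)$.

**(B)** $f\in C^\infty([0,1])$, $f'(0)<0$, $f<0$ on $(0,\theta)$, $f>0$ on $(\theta,1)$, $f'(\theta)>0$, and $\int_0^1f>0$.

We rescale so that the minimal speed of planar fronts in case (K), and their unique speed in case (B), equals $2$. In case (K) this means $f'(0)=1$.

Call $u$ an *invasion* if for every $\varepsilon>0$ there is $t_\varepsilon$ such that $u(t,x)\ge\varepsilon$ implies $u(t',x)\ge1-\varepsilon$ for all $t'\ge t+t_\varepsilon$.

Call $u$ a *transition front* if for every $\varepsilon>0$ there is $L$ such that, whenever $\varepsilon\le u(t,x)\le1-\varepsilon$, the function $u(t,\cdot)$ takes values below $\varepsilon$ and above $1-\varepsilon$ in $B_L(x)$. Transition fronts in the sense of Berestycki and Hamel [3, 9] have this property, and Corollary 4 gives the converse.

**Proposition 1.** *In case (K), every entire solution $0<u<1$ is an invasion. In case (B), $u$ is an invasion if and only if $u_t\ge0$ and $u(t,x)\to0$ as $t\to-\infty$ for each $x$, and every transition front is an invasion. In both cases $t_\varepsilon$ can be chosen independent of $u$.*

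Let $\mathcal E$ be the set of invasions, with locally uniform convergence. Put
$$\Sigma=\{|p|\le1\}\ \text{ in case (K)},\qquad \Sigma=\{|p|=1\}\ \text{ in case (B)},\qquad E_p(t,x)=e^{(1+|p|^2)t-p\cdot x}.$$
Let $\mathcal M$ be the set of nonzero finite positive measures on $\Sigma$, with weak convergence. In case (B), define $T(x)$ by $u(T(x),x)=1/2$.

**Theorem 2.** *For every $u\in\mathcal E$ the following weak limit exists on $\Sigma$:*
$$\mu_u=\lim_{s\to\infty}(s/\pi)^{N/2}(1-|p|^2)\,e^{s(1-|p|^2)}\,u(-s,-2sp)\,dp\qquad\text{in case (K)},\tag{2}$$
$$\mu_u=\lim_{r\to\infty}(r/2\pi)^{(N-1)/2}\,e^{-r-2T(-rp)}\,dp\qquad\text{in case (B)}.\tag{3}$$
*The map $u\mapsto\mu_u$ is a homeomorphism of $\mathcal E$ onto $\mathcal M$. Writing $h_u=\int E_p\,d\mu_u(p)$, we have:*

*(a) The measure of $u(t+\cdot,x+\cdot)$ is $E_p(t,x)\,\mu_u(dp)$.*

*(b) If $\mu_u\le\mu_v$, then $u\le v$.*

*(c) Uniformly in $u,t,x$: $u(t,x)\to0$ if and only if $h_u(t,x)\to0$, and $u(t,x)\to1$ if and only if $h_u(t,x)\to\infty$.*

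Thus $u\mapsto h_u$ conjugates (1) on $\mathcal E$ to the linear equation $h_t=\Delta h+h$. In case (B), for example,
$$T(x)=-\tfrac12\log\int e^{-p\cdot x}\,d\mu_u(p)+O(1),$$
with a bound depending only on $f$ and $N$. A Dirac mass at $p\ne0$ corresponds to a planar front of direction $p/|p|$ and speed $|p|+1/|p|$.

**Corollary 3 (travelling waves).** *Let $c>0$ and $|e|=1$. Consider the solutions $0<U(x-cte)<1$. In case (B), require that $U$ decrease to $0$ along each line of direction $e$. These waves correspond bijectively to the measures in $\mathcal M$ carried by $\{1+|p|^2=c\,p\cdot e\}$. In particular $c\ge2$, and all waves of speed $2$ are planar. Bistable waves of speed $c>2$ are parametrized by the measures on an $(N-2)$-sphere.*

**Corollary 4 (transition fronts).** *Transition fronts correspond bijectively to the measures in $\mathcal M$ whose support lies in some open half-space $\{p\cdot e>0\}$. Each level set of such a front stays within bounded distance of the boundary of the convex set $\{h_u(t,\cdot)<1\}$. This boundary is a uniformly Lipschitz graph.*

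**Corollary 5 (the Hamel–Rossi conjectures).** *Assume (K) and $N=1$. Let $0<u<1$ be any entire solution, and let $[a,b]$ be the convex hull of $\operatorname{supp}\mu_u$.*

*(i) The limit $\lambda=-\lim_{x\to+\infty}x^{-1}\log u(0,x)$ exists and equals $\max(a,0)$. The solution is a transition front with $1$ on the left and $0$ on the right if and only if $\lambda>0$.*

*(ii) In that case $u$ has past speed $c_-=b+1/b$ and future speed $c_+=\lambda+1/\lambda\ge c_-$. Suitably centred, it converges in $C^2(\mathbb R)$ as $t\to\pm\infty$ to the profile of speed $c_\pm$.*

*(iii) A transition front with a global mean speed, critical or not, is a travelling front.*

### Previous results and what is new

**Bistable equations.** Known nonplanar examples include V-shaped, conical and pyramidal waves, and waves associated with convex bodies [10, 17, 19]. Hamel, Monneau and Roquejoffre [10] classified waves with Lipschitz level sets in dimension two. Hamel [9] showed that all transition fronts have the planar mean speed, and Guo and Hamel [6] showed that they increase in time. Wang [20] proved Lipschitz bounds for level sets, described their blow-downs, and posed the classification of waves as his Problem 3. Guo and Wang [7] classified the transition fronts with finitely many facets.

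Case (B) of Theorem 2 needs no assumption on the dimension, the shape, or the number of facets. To my knowledge, existence for arbitrary measures, uniqueness and completeness are all new.

**KPP equations.** For concave $f$, Hamel and Nadirashvili [11] built solutions from measures. They classified those that tend to $0$ on $\{|x|\le c|t|\}$ as $t\to-\infty$ for some $c>2$. Under that restriction Hamel and Rossi [13] obtained the speeds, profiles and decay criterion of Corollary 5, and they conjectured the general case. Zlatoš [21] and Alwan et al. [1] studied which solutions built from the linearized equation are transition fronts.

Recently Guo, Wang and Zhou [8] proved, for concave $f$, the Hamel–Nadirashvili conjecture that finite mixtures of planar fronts are dense. They give the solution set an ordered linear structure and represent its critical part by measures on the sphere. So for concave $f$, case (K) overlaps with their work. Here we remove concavity and give one explicit homeomorphism covering critical and noncritical solutions together. The density theorem is a consequence. Our proof is independent of theirs.

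**Method.** We construct $\mu_u$ as a continuous, translation-equivariant trace at $t=-\infty$. The sliding method [4] then forces injectivity.

In case (K), $\mu_u$ is an initial trace for the heat equation in a ball. The nonlinearity acts as a Dirichlet condition, an idea familiar from [12].

In case (B), we show that $e^{-2T}$ solves $\Delta H=H$ up to an integrable error. This Hopf–Cole transform appears for nearly planar fronts in [18]. Logarithms of Laplace transforms appear as subsolutions of forced mean curvature flow in [16]. Our barriers adapt those of [5, 17, 19].

## 2. Invasions and sliding

Entire solutions with values in $[0,1]$ form a compact set in $C^{1,2}_{loc}$, and in $C^\infty_{loc}$ in case (B). Two ordered ones that touch coincide. Together with the spreading theorem of Aronson and Weinberger [2], this gives:

**(S)** There is $a_0<1$ such that, for $|\xi|<2$, we have $u(t,x+t\xi)\to1$ as $t\to+\infty$, locally uniformly in $x$ and uniformly among entire solutions with $u(0,0)\ge a_0$. In case (K), any $a_0>0$ will do.

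**Lemma 6.** *Let $u,v\in\mathcal E$, $\eta\in\mathbb R^{1+N}$, $v_\sigma=v(\cdot+\sigma\eta)$ and $\sigma_0>0$. Assume:*

*(i) For each $\varepsilon>0$, $\inf_{\{u\ge\varepsilon\}}v_\sigma\to1$ as $\sigma\to\infty$.*

*(ii) For $\sigma\ge\sigma_0$, no sequence of translations makes $u$ and $v_\sigma$ converge to a common limit other than $0$ or $1$.*

*(iii) In case (K), there is $\delta>0$ such that $u\le v_\sigma$ on $\{u\le\delta\}$ for all $\sigma\ge\sigma_0$.*

*Then $u\le v_{\sigma_0}$. If $u=v$, then (ii) follows from (i).*

*Proof.* Take $\delta$ so small that $f'\le-\beta<0$ on $[1-2\delta,1]$, and also on $[0,\delta]$ in case (B). Let $I=\{\delta\le u\le1-\delta\}$. Suppose that $\sigma\ge\sigma_0$ satisfies
$$u\le v_\sigma\ \text{ on } I,\qquad v_\sigma\ge1-2\delta\ \text{ on }\{u>1-\delta\}.\tag{4}$$
Then $w=u-v_\sigma$ satisfies $w_t\le\Delta w-\beta w$ on $\{w>0\}$. As $w$ is bounded and entire, $w\le0$.

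By (i), (4) holds for large $\sigma$. If $u\le v_\sigma$, then $\inf_I(v_\sigma-u)>0$, by (ii) and the strong maximum principle. So (4) holds for nearby values of $\sigma$. The set $\{\sigma\ge\sigma_0:u\le v_\sigma\}$ is therefore nonempty, open and closed in $[\sigma_0,\infty)$.

If $u=v$, a common limit is $\sigma\eta$-periodic and inherits (i), so it is $0$ or $1$. ∎

*Proof of Proposition 1.* Case (K) and the assertion on transition fronts follow from (S). Any invasion tends to $0$ as $t\to-\infty$ and to $1$ as $t\to+\infty$. In case (B), (S) and Lemma 6, with $u=v$ and $\eta=(1,\xi)$, $|\xi|<2$, show that invasions satisfy
$$u_t\ge2|\nabla u|.\tag{5}$$

It remains to prove, uniformly among solutions with $u_t\ge0$ and $u(-\infty,\cdot)=0$, that
$$u_t\ge c_\varepsilon>0\quad\text{on }\{\varepsilon\le u\le1-\varepsilon\}.\tag{6}$$
If this fails, a sequence $u_n$ of such solutions converges to a steady state $0<w<1$.

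We use [15, Theorem 1.1]: if $f$ has finitely many zeros, all nondegenerate, and there is no nonconstant bounded stable steady state in dimension one, then all bounded stable steady states are constant. This applies here, because one-dimensional stable states are monotone and the primitive of $f$ takes distinct values at $0,\theta,1$. The constant $\theta$ is unstable. Hence $w$ is unstable.

So on some ball $\Delta+f'(w)$ has a Dirichlet eigenfunction $\phi>0$ with eigenvalue $\lambda>0$. For small $a>0$, Hopf's lemma shows that $\chi=\phi^{1+a}$ satisfies
$$(\Delta+f'(w))\chi=\big((1+a)\lambda-af'(w)\big)\chi+a(1+a)\phi^{a-1}|\nabla\phi|^2\ge c>0.$$
For small $\kappa>0$ and then large $n$, the function $u_n(0,\cdot)-\kappa\chi$ is thus a positive stationary supersolution in the ball. It dominates $u_n(t,\cdot)$ on the boundary for $t\le0$, and on the whole ball for very negative $t$. Comparison at $t=0$ gives a contradiction. ∎

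In particular, $\mathcal E\cup\{0,1\}$ is compact.

## 3. Reduction to the construction of the trace

Sections 4 and 5 prove the following.

**Proposition 7.** *The limits (2) and (3) exist. They define a continuous map $\mathcal E\to\mathcal M$ that satisfies (a) and has dense image. In case (K), moreover:*

*(d) For each $\sigma_0>0$ there is $\delta>0$ such that $e^{\sigma_0}\mu_u\le\mu_v$ implies $u\le v$ on $\{u\le\delta\}$.*

*(e) $h_u/3\le u\le5h_u\log(1/h_u)$ wherever $h_u$ is small enough.*

*Proof of Theorem 2.* We first prove (c), using only continuity and (a). By compactness, $|\log h_u|\le C_\varepsilon$ on $\{\varepsilon\le u\le1-\varepsilon\}$. If $u(t,x)$ is small, then $u(t',x)=1/2$ at some later time, and $t'-t$ is large by compactness. Since $h_u\le\partial_th_u\le2h_u$, the value $h_u(t,x)$ is small. Likewise $h_u$ is large where $u$ is near $1$. These three facts give (c).

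Suppose $\mu_u\le\mu_v$. We apply Lemma 6 with $\eta=(1,0)$, noting that $\mu_{v_\sigma}\ge e^\sigma\mu_u$. Condition (i) follows from (c), and (iii) follows from (d). A common limit $w\in\mathcal E$ would satisfy $\mu_w\ge e^\sigma\mu_w$, so (ii) holds. Letting $\sigma_0\to0$ gives (b), and hence injectivity.

By (c) and compactness the map is proper. A continuous proper injection with dense image is a homeomorphism onto $\mathcal M$. ∎

*Proof of Corollary 3.* These waves are invasions by Proposition 1. By (a) and injectivity, $u$ is invariant under the translation $(t,x)$ exactly when $E_p(t,x)=1$ on $\operatorname{supp}\mu_u$. Apply this to the translations $(t,cte)$. The same criterion shows that Dirac masses give planar fronts. ∎

*Proof of Corollary 4.* If $p\cdot e\ge\kappa>0$ on the support, then $e\cdot\nabla\log h_u\le-\kappa$ and $|\nabla\log h_u|\le1$. With (c), this shows that $u$ is a transition front with the stated geometry.

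Conversely, let $u$ be a transition front. By (c) there is $L$ such that, if $h_u(t,x)=1$, then $h_u(t,y)\le e^{-2}$ for some $y\in B_L(x)$. Then $h_u(t',y)=1$ for some $t'\ge t+1$. Iterating gives points with $|x_n|\le Ln$ and $h_u(0,x_n)\le Ce^{-n}$. Any limit point $\xi$ of $x_n/n$ satisfies $p\cdot\xi\ge1$ on the support. ∎

*Proof of Corollary 5.* If $\mu_u([-1,0])>0$, then $h_u(0,\cdot)$, and hence $u(0,\cdot)$, is bounded away from zero on $x>0$. So $\lambda=0$. Otherwise $h_u(0,x)\to0$ and $-x^{-1}\log h_u(0,x)\to a$, so $\lambda=a$ by (e). Corollary 4 and (c) complete (i).

Let $a>0$ and $c(p)=p+1/p$. Define the position $X(t)$ by $h_u(t,X(t))=1$. The solution $u(t+\cdot,X(t)+\cdot)$ corresponds to the probability measure
$$\mu^t=e^{p(c(p)t-X(t))}\mu_u.$$
Since $c(p)$ is strictly decreasing on $(0,1]$, having mass one forces $X(t)/t\to c(a)$ as $t\to+\infty$. Then $\mu^t\to\delta_a$. Likewise $X(t)/t\to c(b)$ and $\mu^t\to\delta_b$ as $t\to-\infty$. Theorem 2 gives local convergence of the profiles. By (c) and parabolic estimates, the convergence holds in $C^2(\mathbb R)$. Finally, a global mean speed forces $a=b$. ∎

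## 4. The trace in case (K)

Fix $\kappa>0$. The estimates of this section are uniform among $u\in\mathcal E$ with $u(0,0)\le1-\kappa$. We write $G_t$ for the heat kernel and $B$ for the open unit ball.

**Lemma 8.** *There is $L$ such that $u(-s,x)\le s^{-3}$ for large $s$ and $|x|\le2s-L\log s$.*

*Proof.* Suppose $u(t_0,x_0)\ge a$. The gradient bound and $f\ge0$ give
$$u(t_0+1,x_0+x)\ge c\,a^{N+1}e^{-|x|^2/2}.\tag{7}$$
Let $\phi$ be the principal Dirichlet eigenfunction of a ball with eigenvalue $1/4$. Then $be^{t/4}\phi$ is a subsolution as long as it is below a fixed small constant. With (7) and (S), this gives
$$u(t,x_0)>1-\kappa\quad\text{for all }t\ge t_0+C\log(2/a).\tag{8}$$

Next, for $|e|=1$ and $\xi=x\cdot e-2t$, put
$$w=\xi_+e^{-\xi}\,t^{-(N+4)/2}e^{-|x-2te|^2/4t},\qquad t\ge1/4.$$
Where $w>0$ we have $w_t-\Delta w-w=-w/t$. Also $w\le C/t$ and $f(v)\ge v-Cv^2$. So $bw$ is a subsolution for all small $b$. Moreover $w(1/4,x)\le Ce^{-|x|^2/2}$.

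Now let $u(-s,x_0)\ge s^{-3}$ with $|x_0|\le2s$. Use (7) to compare $u$ with $bw$, where $e=-x_0/|x_0|$, and evaluate at $\xi=1$. (If $|x_0|\le3/2$, use (7) alone.) We obtain $u(t_1,0)\ge s^{-C}$ at some $t_1\le-s+|x_0|/2+1$. By (8), $t_1+C\log s>0$, which is the claim. ∎

### 4.1 The Appell transform

Put $\tau=1/(4s)$, $\ell=\log(1/\tau)$, $\psi(p)=1-|p|^2$, and
$$V(\tau,p)=(4\pi\tau)^{-N/2}e^{\psi/4\tau}u(-s,-2sp).$$
This transformation sends $E_q$ to $G_\tau(p-q)$, and (2) reads $\mu_u=\lim_{\tau\to0}\psi_+V$. A direct computation gives
$$V_\tau-\Delta V=-F,\qquad F=\frac{V}{4\tau^2}\Big(1-\frac{f(u)}u\Big)\ge0.$$
By Lemma 8 and $u\le1$, for a large $L$ and all small $\tau$,
$$\begin{gathered}F\le V\ \text{ on }\{\psi>L\tau\ell\},\qquad V+F\le\tau^{-C}\ \text{ on }\{|\psi|\le L\tau\ell\},\\ \int_{\{\psi<-L\tau\ell\}}(1+|\psi|)(V+F)\le\tau^2.\end{gathered}\tag{9}$$

Set $A(\tau)=\int V$ and $m(\tau)=\int V\psi_+$. Then $A'=-\int F\le0$. Since $f(u)\le u$,
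$$A(\tau)=e^s\big(G_s*u(-s,\cdot)\big)(0)\ge u(0,0).$$
We also have
$$\begin{gathered}\Big(\int V\psi\Big)'=-2NA-\int F\psi,\\ \int V\psi_-\le L\tau\ell A+\tau^2,\qquad\int F|\psi|\le-L\tau\ell A'+A+\tau^2.\end{gathered}\tag{10}$$
By (9), $A\le m/\tau+\tau^{-C}$, $\int V\psi_-\le\tau^{-C}$ and $\int F|\psi|\le m+\tau^{-C}$. Gronwall's lemma for $\int V\psi$ therefore gives a first bound $A\le\tau^{-C}$.

### 4.2 Existence of the trace

Let $m_j=m(2^{-j})$ and $a_j=2^{-j/2}A(2^{-j})$. Integrating (10) gives
$$|m_{j+1}-m_j|\le Cj2^{-j/2}a_{j+1}+C4^{-j}.\tag{11}$$
We have $V(\tau)\le G_{\tau/2}*V(\tau/2)$. Any translate of $G_{\tau/2}$ has mass at most $C\varepsilon$ in the shell $\{|\psi|\le\varepsilon\sqrt\tau\}$. So, with $\bar m_j=m_j+2^{-j}$,
$$a_j\le\varepsilon^{-1}\bar m_j+C\varepsilon a_{j+1}\qquad(j\ge j_0(\varepsilon)).$$

Fix $\varepsilon$ small. We claim that $a_j\le2\bar m_j/\varepsilon$ for all large $j$. If this fails at $j$, then $a_{j+1}\ge a_j/(2C\varepsilon)\ge2a_j$. By (11),
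$$2\bar m_{j+1}/\varepsilon\le a_j+o(1)\,a_{j+1}<a_{j+1},$$
so it also fails at $j+1$. Then $a_j$ grows at least like $(2C\varepsilon)^{-j}$, contradicting $A\le\tau^{-C}$. This proves the claim.

Now (11) gives
$$|m_{j+1}-m_j|\le Cj2^{-j/2}m_{j+1}+C2^{-j}.$$
Hence $m_j$ is uniformly bounded, converges to some $m_\infty$, and satisfies $m_j\le2m_\infty+C2^{-j}$ for large $j$. Since $2^{-j/2}u(0,0)\le a_j\le C\bar m_j$, we conclude that
$$m_\infty>0,\qquad A(\tau)\le C\tau^{-1/2}.$$
Combining this with (10) and the identity $m'=-2N\int_BV+2\int_{\partial B}V-\int F\psi_+$ gives
$$\int V(\tau)\psi_-+\int_0^\tau\Big(A+\int F|\psi|+\int_{\partial B}V\Big)\le C\sqrt\tau\,\ell.\tag{12}$$

For $\chi\in C_c^\infty(\mathbb R^N)$ we have $(\int V\psi\chi)'=\int V\Delta(\psi\chi)-\int F\psi\chi$. By (12), $\int V\psi_+\chi$ converges as $\tau\to0$, uniformly in $u$. So $\mu_u$ exists, has mass $m_\infty>0$, and depends continuously on $u$.

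To prove (a), write, with $p=-y/2s$,
$$\int\chi\,d\mu_u=\lim_{s\to\infty}\int(\psi\chi)(p)\,e^sG_s(y)\,u(-s,y)\,dy.$$
Translating $u$ by $(t,x)$ replaces $(s,y)$ by $(s+t,y-x)$ in the kernel, which becomes
$$\big[(\psi\chi)(p)E_p(t,x)+O(1/s)\big]e^sG_s(y).$$
The total error is $O(\tau A)$, which tends to $0$. This proves (a). As shown in Section 3, (c) follows.

### 4.3 Small values of $u$

Let $k_\tau$ be the Dirichlet heat kernel of $B$ with pole $0$. For small $\tau$ and $|e|=1$,
$$G_\tau(p)-G_\tau(e)\le k_\tau(p)\le G_\tau(p)\big(1-e^{-(1-|p|)/\tau}\big).$$
The first inequality is the maximum principle, and the second is comparison with a half-space. With $\gamma_\tau=G_\tau(e)/\tau$, it follows that
$$\max(\gamma_\tau/4,\ G_\tau/2)\le k_\tau/\psi\le G_\tau/\tau.\tag{13}$$
The function $k_\tau/\psi$ extends continuously to $\overline B$. Put $I_\tau(\mu)=\int(k_\tau/\psi)\,d\mu$. We claim that, uniformly as $\tau\to0$,
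$$V(\tau,0)=I_\tau(\mu_u)+o\big(I_\tau(\mu_u)+\gamma_\tau\big).\tag{14}$$

For $0<\sigma<\tau$ let $J(\sigma)=\int_BV(\sigma)k_{\tau-\sigma}$. Then $J(0+)=I_\tau(\mu_u)$, $J(\tau-)=V(\tau,0)$, and
$$J'=\int_{\partial B}V|\partial_nk_{\tau-\sigma}|-\int_BFk_{\tau-\sigma}.$$
For $|p|^2\ge3/4$ and $t\le\tau$ we have $\partial_t\log(G_t(p)/t)\ge1/(8\tau^2)$. So on the layer $0\le\psi\le L\sigma\log(1/\sigma)$,
$$k_{\tau-\sigma}\le\gamma_\tau\psi\exp\Big(\frac{L\sigma\log(1/\sigma)}{4\tau}-\frac\sigma{8\tau^2}\Big)\le C\gamma_\tau\psi.$$
Indeed, the exponent is positive only if $\sigma<e^{-1/(2L\tau)}$, and then it is $o(1)$. In the rest of $B$ we have $F\le V$. Hence (12) gives
$$|J(\sigma)-J(0+)|\le C\gamma_\tau\sqrt\tau\,\ell+\int_0^\sigma J,$$
which proves (14).

For (d), suppose that $e^{\sigma_0}\mu_u\le\mu_v$ and $v(P)<u(P)\le\delta$. Translate so that $P=(-s,0)$ and $\mu_v$ has mass one. By (c), $u(0,0)$ and $v(0,0)$ stay away from $1$, and $s\to\infty$ as $\delta\to0$. We have $I_\tau(\mu_v)\ge\gamma_\tau/4$ and $I_\tau(\mu_u)\le e^{-\sigma_0}I_\tau(\mu_v)$. So (14) gives $u(P)/v(P)\le e^{-\sigma_0}+o(1)$, a contradiction for small $\delta$.

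For (e), normalize $\mu_u$ in the same way. Then (13) and (14) give $h_u/3\le u\le5sh_u$ at $(-s,0)$, while $h_u(-s,0)\le e^{-s}$.

### 4.4 Dense image

Take finitely many distinct $p_i$ with $0<|p_i|<1$, and numbers $b_i>0$. There are classical planar fronts $U_i\le b_iE_{p_i}$ with $U_i\sim b_iE_{p_i}$ as $E_{p_i}\to0$. Solving Cauchy problems from times tending to $-\infty$ gives an entire solution with
$$\max_iU_i\le u\le\min\Big(1,\sum_i b_iE_{p_i}\Big).$$
Then $V\le\sum b_iG_\tau(p-p_i)$, and $V\ge(1-o(1))b_iG_\tau(p-p_i)$ near $p_i$. So $\mu_u=\sum b_i\psi(p_i)\delta_{p_i}$. These measures are dense in $\mathcal M$. This proves Proposition 7 in case (K).

## 5. The trace in case (B)

Constants now depend only on $f$ and $N$ unless stated otherwise. Write $\mathcal Nu=u_t-\Delta u-f(u)$. Let $\varphi$ be the planar profile:
$$\varphi''+2\varphi'+f(\varphi)=0,\qquad\varphi(-\infty)=1,\quad\varphi(0)=\tfrac12,\quad\varphi(+\infty)=0.$$
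It is unique, $\varphi'<0$ decays exponentially, and $|\varphi''|\le C|\varphi'|$ [5]. Extend $f$ smoothly beyond $1$. Since $f'(0),f'(1)<0$, there are $K,\beta>0$ and $0<\delta<\min(\frac14,\theta,\frac1{2K})$ such that
$$f(\varphi+q)-f(\varphi)\le(K|\varphi'|-2\beta)q\qquad(0\le q\le\delta).\tag{15}$$
We also use the classical spectral gap of $\mathcal L=\partial^2+2\partial+f'(\varphi)$ on bounded uniformly continuous functions [14, §5.4]. For some bounded linear functional $\Pi$, after decreasing $\beta$,
$$\|e^{t\mathcal L}w-\Pi(w)\varphi'\|_\infty\le Ce^{-\beta t}\|w\|_\infty.\tag{16}$$

For $u\in\mathcal E$ put $d=2T$ and $H=e^{-d}$. By (5) and (6), $|\nabla d|\le1$ and the higher derivatives of $d$ are bounded. Also, $u$ tends uniformly to $0$ and to $1$ as $2t-d(x)$ tends to $-\infty$ and to $+\infty$. We have
$$\Delta H=(1+R)H,\qquad R=|\nabla d|^2-1-\Delta d,\qquad |R|\le C.$$
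Define
$$Z(x,y)=|x-y|+d(y)-d(x),\qquad\omega_{xy}=\frac{x-y}{|x-y|},\qquad e(x)=-\frac x{|x|},\qquad D=1-e\cdot\nabla d.$$
Then $0\le Z(x,y)\le2|x-y|$, $Z(x,z)\le Z(x,y)+Z(y,z)$, and $|\nabla d-e|^2\le2D$.

Since $H(x)=H(0)e^{|x|-Z(0,x)}$, only points with $Z(0,x)\le\log^2|x|$ matter in (3). Our goal is to show that $R$ decays at an integrable rate at these points.

### 5.1 Backward rays

**Lemma 9.** *For all $x$ and $r\ge2$ there is $y$ with $|x-y|=r$ and $Z(x,y)\le C\log r$.*

*Proof.* We may take $x=0$ and $r$ large. Shift time so that $\min_{\overline B_r}d$ equals a constant large enough to ensure $u(0,\cdot)\le\delta/2$ in $B_r$. With $\langle x\rangle=(1+|x|^2)^{1/2}$, put
$$\bar u=\varphi(\rho(t)-\langle x\rangle)+q(t),\qquad q=\frac\delta2e^{-\beta t}+\frac{C_1}{\beta\rho},\qquad\rho'=-2-Kq,\quad\rho(0)=r-C_2.$$
For large $C_2$ we have $\bar u\ge u$ at $t=0$. By the exponential decay of $\varphi'$ and $\varphi''$, we can choose $C_1$ so that the curvature terms $\varphi''\langle x\rangle^{-2}+\varphi'\Delta\langle x\rangle$ are bounded by $C_1/\rho$. By (15),
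$$\mathcal N\bar u\ge q'+2\beta q-C_1/\rho\ge0$$
until the time $t_1$ at which $\rho$ reaches a large constant $\rho_0$. Hence $u(t_1,0)<1/2$. Since $\int_0^{t_1}q\le C\log r$, we get $d(0)>2t_1\ge r-C\log r$.

A minimum point of $d$ in $\overline B_r$ therefore lies within $C\log r$ of $\partial B_r$. Let $y$ be its radial projection onto $\partial B_r$. ∎

**Lemma 10.** *Let $r$ be large, $\ell=\log r$, $|x|\ge r/2$ and $Z(0,x)\le\ell^4$. If $0<a=|x-y|\le r$, then*
$$|\omega_{xy}-e(x)|^2\le C\,\frac{Z(x,y)+\log(2+a)}a+C\,\frac{\ell^4}r.\tag{17}$$

*Proof.* For any three points,
$$\min(|x-y|,|y-z|)\,|\omega_{xy}-\omega_{yz}|^2\le4\big(|x-y|+|y-z|-|x-z|\big)\le4\big(Z(x,y)+Z(y,z)\big).\tag{18}$$
Put $\vartheta^2=(Z(x,y)+\log(2+a))/a$. We may assume that $\vartheta$ is small, so $a\ge2$.

Let $y_0=x$ and $y_1=y$. For $k\ge1$, use Lemma 9 to choose $y_{k+1}$ with $|y_{k+1}-y_k|=2^ka$ and $Z(y_k,y_{k+1})\le C\log(2^ka)$. Stop at the first $n$ with $|y_n-y_{n-1}|\ge r$.

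By (18), the changes of direction along this chain sum to at most $C\vartheta$. Hence $|\omega_{xy_n}-\omega_{xy}|\le C\vartheta$ and $|x-y_n|\ge r/2$. Also $Z(x,y_n)\le Z(x,y)+C\ell^2$. Now apply (18) to the points $0,x,y_n$. ∎

### 5.2 Nearly planar fronts

Write $x=(x_1,x')$, and let $Q_\rho$ be the ball of radius $\rho$ about the origin of $\mathbb R^{1+N}$. In this subsection $\varphi$ and $\varphi'$ are evaluated at $x_1-2t$ unless indicated otherwise.

**Lemma 11.** *Let $\rho$ be large and $\rho^{-100}\le A\le1$. If $|u-\varphi|\le A$ in $Q_{\rho^2}$, then there is a solution $b(t,x')$ of $b_t=\Delta'b$ in $\{t>-3\rho\}$ such that $|b|\le CA$ and*
$$u=\varphi+b\varphi'+O(\rho A^2)\quad\text{in }C^2(Q_\rho).$$

*Proof.* Let $w=u-\varphi$ and $\mathcal P=\partial_t-\Delta-f'(\varphi)$. In $Q_{\rho^2-1}$, interior estimates show that $w$ and its derivatives are $O(A)$. So $\mathcal Pw$ and its derivatives are $O(A^2)$.

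Take a cutoff $\chi(x)$ equal to $1$ on $B_{\rho^2/3}$ and supported in $B_{\rho^2/2}$. Solve $\mathcal PW=\chi\mathcal Pw$ with $W=\chi w$ at $t=-3\rho$. In the moving frame the solution operator is $e^{t\Delta'}e^{t\mathcal L}$. So (16) and Duhamel's formula give
$$W=b\varphi'+O(Ae^{-\beta\rho}+\rho A^2)\qquad(|t|\le2\rho),$$
with $b$ as stated.

In $B_{\rho^2/3}$, the maximum principle gives $|W-w|\le C\rho A\,e^{C(t+3\rho)+\langle x\rangle-\rho^2/3}$, which is negligible in $Q_{2\rho}$. Thus $w-b\varphi'=O(\rho A^2)$ there. Since $\mathcal P(b\varphi')=0$, interior estimates give the bound in $C^2$. ∎

**Lemma 12.** *Let $\varepsilon$ be small and let $e$ be a fixed unit vector. If $1-e\cdot\nabla d\le\varepsilon^2$ in $B_{1/\varepsilon}(x_0)$, then $|R(x_0)|\le C\varepsilon^{161/80}$.*

*Proof.* Take $x_0=0$, $d(0)=0$ and $e=e_1$.

*Step 1: derivative bounds.* By (5), $v=u_t+2u_{x_1}\ge0$. It solves the linearized equation, and it equals $u_t(1-d_{x_1})$ on $\{u=1/2\}$. Choose $C_1$ so that $f'(u)\le-\beta$ where $|2t-d(x)|\ge C_1$.

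Let $|x|\le3/(4\varepsilon)$ and $|2t-d(x)|\le C_1$. The point of $\{u=1/2\}$ above $x+(2C_1+4)e$ is at bounded distance from $(t,x)$, and its time is at least $t+1$. Harnack's inequality gives $v(t,x)\le C\varepsilon^2$. Where $|2t-d(x)|\ge C_1$, compare $v$ with $C\varepsilon^2+Ce^{\beta'(\langle x\rangle-3/(4\varepsilon))}$ for a small $\beta'>0$. Using (5) again, we get
$$0\le v\le C\varepsilon^2,\qquad|\nabla'u|^2\le\tfrac14u_t^2-u_{x_1}^2\le C\varepsilon^2\qquad\text{in }\mathbb R\times B_{1/(2\varepsilon)}.\tag{19}$$

*Step 2: closeness to a planar front.* By (19) and interior estimates, $U(\xi)=u(-\xi/2,0)$ satisfies $U''+2U'+f(U)=O(\varepsilon)$ on $\mathbb R$. By compactness and uniqueness of the profile, $w(\xi)=U(\xi)-\varphi(\xi)$ tends to $0$ uniformly as $\varepsilon\to0$.

By (16), $w=\Pi(w)\varphi'-\int_0^\infty e^{t\mathcal L}\mathcal Lw\,dt$ and $\Pi(\mathcal Lw)=0$. As $w(0)=0$, this gives
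$$\|w\|_\infty\le C\|\mathcal Lw\|_\infty\le C(\varepsilon+\|w\|_\infty^2).$$
Thus $\|w\|_\infty\le C\varepsilon$, and by (19),
$$|u-\varphi|\le C\varepsilon(1+|x'|)\quad\text{in }\mathbb R\times B_{1/(2\varepsilon)}.\tag{20}$$

*Step 3: a better plane.* Apply Lemma 11 with $\rho=\varepsilon^{-1/8}$ and $A=C\varepsilon^{3/4}$. The error is $O(\varepsilon^{11/8})$, so $b(0)=O(\varepsilon^{11/8})$. Evaluating (20) on $x_1=2t$ gives $|b|\le C\varepsilon\sqrt\rho$ for $|t|\le\rho/4$ and $|x'|\le\sqrt\rho$. On half of this cylinder,
$$|\nabla'b|\le C\varepsilon,\qquad|b_t|+|\nabla'^2b|\le C\varepsilon^{17/16}.$$
Let $\rho_1=\varepsilon^{-1/80}$, and let $\tilde e$ be the unit vector in the direction $(1,\nabla'b(0))$. Taylor's formula gives
$$|u-\varphi(\tilde e\cdot x-2t)|\le C\varepsilon^{17/16}\rho_1^4=C\varepsilon^{81/80}\quad\text{in }Q_{\rho_1^2}.$$
Since $|\tilde e-e|\le C\varepsilon$, (19) also gives $u_t+2\tilde e\cdot\nabla u=O(\varepsilon^2)$.

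*Step 4: the curvature term.* Rotate so that $\tilde e=e_1$, and apply Lemma 11 with $\rho_1$ and $A=C\varepsilon^{81/80}$. For a new caloric function $b=O(\varepsilon^{81/80})$,
$$u=\varphi+b\varphi'+O(\varepsilon^{161/80})\quad\text{in }C^2(Q_{\rho_1}).$$
Applying $\partial_t+2\partial_{x_1}$ gives $b_t=O(\varepsilon^2)$ for $|t|\le\rho_1/4$ and $|x'|\le\sqrt{\rho_1}$. Hence $b_{tt}(0)=O(\varepsilon^2/\rho_1)=O(\varepsilon^{161/80})$.

By the implicit function theorem, $d=x_1+b(x_1/2,x')+O(\varepsilon^{161/80})$ in $C^2$ near $0$. Therefore
$$R(0)=\big(b_t-\Delta'b-\tfrac14b_{tt}\big)(0)+O(\varepsilon^{161/80})=O(\varepsilon^{161/80}).\qquad∎$$

### 5.3 Improvement of flatness

**Proposition 13.** *Let $\gamma=1/1000$. If $r=|x|$ is large and $Z(0,x)\le\log^2r$, then $D(x)\le r^{-1/2}$ and $|R(x)|\le r^{-1-\gamma}$.*

*Proof.* Put $\ell=\log r$ and
$$\Omega_j=\big\{x:\ \big||x|-r\big|\le r/4-jr/\ell^2,\ \ Z(0,x)\le\ell^4/2-2j\ell^2\big\}.$$

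*Step 1: $\sup_{\Omega_0}D\to0$ as $r\to\infty$, uniformly in $u$.* Take sequences $u_n$, $r_n\to\infty$ and $x_n\in\Omega_0$. Move $(T_n(x_n),x_n)$ to the origin. Along a subsequence, the solutions converge to some $u\in\mathcal E$, and $e(x_n)\to e$.

The limit satisfies (17) for all $x\ne y$, with $e$ in place of $e(x)$ and without the last term. By Lemma 9,
$$d(x-ae)\le d(x)-a+C\sqrt{a\log a}\qquad(x\in\mathbb R^N,\ a\ge2).$$
So Lemma 6 applies with $u=v$ and $\eta=(-1,-ce)$, for every $c>2$. It gives $u_t+2e\cdot\nabla u\le0$. By (5), $1-e\cdot\nabla d=0$, as required.

*Step 2: the induction.* Fix a small $\varepsilon_0$, and put $\varepsilon_j=2^{-j}\varepsilon_0$ and $\rho_j=\varepsilon_j^{-201/100}$. We show that
$$D\le\varepsilon_j^2\text{ on }\Omega_j\quad\text{and}\quad\rho_j\le r/\ell^5\qquad\Longrightarrow\qquad D\le\varepsilon_{j+1}^2\text{ on }\Omega_{j+1}.\tag{21}$$
Note that $j\le\ell$. Write $\varepsilon=\varepsilon_j$, $\rho=\rho_j$ and $\lambda=\log\rho$. Fix $x\in\Omega_{j+1}$, write $a=|x-y|$, and let
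$$Y=\{y:\ a\le\rho\lambda^2,\ Z(x,y)\le\lambda^2\}.$$

For $y\in Y$ we have $a\le r/\ell^3$ and $Z(0,y)\le Z(0,x)+\ell^2$. In $\Omega_j$ we have $|\nabla Z(0,\cdot)|=|\nabla d-e|\le2\varepsilon$. A continuity argument along segments then gives $B_{1/\varepsilon}(y)\subset\Omega_j$. On this ball $|e(\cdot)-e(y)|\le C/(\varepsilon r)\le\varepsilon$, so $1-e(y)\cdot\nabla d\le4\varepsilon^2$. Lemma 12 yields
$$|R|\le C\varepsilon^{161/80}\le\frac1{2\rho}\quad\text{on }Y.\tag{22}$$

For $1\le\sigma\le\rho$, let $\Gamma_\sigma$ be the radial Green function of $-\Delta+1+1/\sigma$. The standard Bessel estimates give, uniformly for $a\ge1$,
$$\Gamma_\sigma(a)\asymp a^{-(N-1)/2}e^{-a\sqrt{1+1/\sigma}},\qquad\Gamma_\sigma'(a)/\Gamma_\sigma(a)=-1+O(1/\sigma+1/a).$$
Since $H$ and its derivatives are $O(e^{|y|})$, we have $H=\Gamma_\sigma*\big((1/\sigma-R)H\big)$. Equivalently,
$$1=\int(1/\sigma-R)\,d\nu_\sigma,\qquad d\nu_\sigma=\Gamma_\sigma(a)\,e^{a-Z(x,y)}\,dy.$$
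Outside $Y$ we have $a\ge1$, and the density of $\nu_\sigma$ is at most $Ce^{-a/(3\rho)-Z(x,y)}$. So $\nu_\sigma(Y^c)\le C\rho^Ne^{-\lambda^2/6}\le\rho^{-2}$. By (22), $\nu_\sigma(\mathbb R^N)\le3\sigma$.

Since $\Gamma_\rho(a)\le C\Gamma_\sigma(a)$ for $1\le a\le\sigma$, it follows that $\nu_\rho\{1\le a\le\sigma\}\le C\sigma$. Summing over dyadic $\sigma$,
$$\int_{\{a\ge1\}}a^{-1}\,d\nu_\rho\le C\lambda.$$

Differentiating the convolution formula with $\sigma=\rho$ gives
$$D(x)=1+e(x)\cdot\frac{\nabla H(x)}{H(x)}=\int\Big(1+e(x)\cdot\omega_{xy}\,\frac{\Gamma_\rho'(a)}{\Gamma_\rho(a)}\Big)\Big(\frac1\rho-R\Big)\,d\nu_\rho.$$
The set $Y^c$ contributes $O(\rho^{-2})$. The set $\{a\le1\}\subset Y$ contributes $O(1/\rho)$, because $\Gamma_\rho$ and $\Gamma_\rho'$ are locally integrable in $\mathbb R^N$. On the rest of $Y$, Lemma 10 shows that the first factor is
$$\tfrac12|\omega_{xy}-e(x)|^2+O(1/\rho+1/a)=O(\lambda^2/a+1/\rho).$$
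Hence $D(x)\le C\lambda^3/\rho\le\varepsilon^2/4$, provided $\varepsilon_0$ is small. This proves (21).

*Step 3: conclusion.* For large $r$, Step 1 starts the induction. At its last step, $\varepsilon\asymp(\ell^5/r)^{100/201}$. The point $x$ of the statement lies in $\Omega_{j+1}$, so $D(x)\le\varepsilon^2$ and, by (22), $|R(x)|\le C\varepsilon^{161/80}$. Finally, $\frac{161}{80}\cdot\frac{100}{201}>1+\gamma$. ∎

### 5.4 Existence of the trace

Let $u$ range over a compact subset of $\mathcal E$, so that $d(0)$ is bounded. For smooth $\chi$ on $\Sigma$ put
$$m_\chi(r)=(r/2\pi)^{(N-1)/2}e^{-r}\int_\Sigma H(-rp)\chi(p)\,dp.$$
Directions with $Z(0,-rp)>\log^2r$ contribute $O(r^{-k})$ for every $k$. Also $\partial_rZ(0,-rp)=D(-rp)$.

Write $\Delta H=(1+R)H$ in polar coordinates and integrate by parts on the sphere. Proposition 13 gives, uniformly in $u$,
$$m_\chi''+2m_\chi'=O(r^{-1-\gamma}m_1+r^{-k}),\qquad m_\chi'=O(r^{-1/2}m_1+r^{-k}).\tag{23}$$
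So $n=m_1+m_1'/2$ satisfies
$$m_1\le2|n|+Cr^{-k},\qquad|n'|\le Cr^{-1-\gamma}|n|+Cr^{-k}.$$
By Gronwall's lemma, applied in both directions, $n$ is uniformly bounded, converges, and satisfies $|n(r)|\le C|n(\infty)|+Cr^{1-k}$.

Lemma 9 and the Lipschitz bound on $Z$ give $m_1(r)\ge r^{-C_0}$ for large $r$, with $C_0$ independent of $k$. Taking $k$ large shows that $n(\infty)\ne0$.

By (23), each $m_\chi$ now converges, uniformly in $u$. Thus the limit (3) exists, is nonzero, and depends continuously on $u$.

A translation by $t$ in time multiplies $H$ by $e^{2t}$. For a translation by $x$ in space, Proposition 13 gives $\nabla d=p+o(1)$ on the segment from $-rp$ to $x-rp$, whenever $Z(0,-rp)\le\frac12\log^2r$. In those directions $H(x-rp)=H(-rp)e^{-p\cdot x+o(1)}$, and the other directions are negligible. This proves (a).

### 5.5 Dense image

Take finitely many distinct $p_i\in\Sigma$, and numbers $m_i>0$. For small $\alpha>0$ put
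$$\zeta_i=p_i\cdot x-2t-\log m_i,\qquad\zeta=-\frac1\alpha\log\sum_ie^{-\alpha\zeta_i},\qquad w_i=e^{\alpha(\zeta-\zeta_i)}.$$
The weights $w_i$ sum to $1$ and do not depend on $t$. Moreover $\nabla\zeta=\sum w_ip_i$ and $\nabla w_i=\alpha w_i(\nabla\zeta-p_i)$. So
$$S:=1-|\nabla\zeta|^2=\tfrac12\sum_{i,j}w_iw_j|p_i-p_j|^2$$
satisfies
$$S\le4(1-w_i),\qquad|\nabla^2\zeta|+|\nabla S|+|\nabla^2S|\le C\alpha S.$$

For $\kappa<1$ close to $1$, let $g=(1-\kappa S)^{-1/2}$. Then
$$2(g-1)\ge\kappa Sg,\qquad0\le1-g^2(1-S)\le\sqrt{1-\kappa}\,Sg.$$
Put $\bar u=\varphi(g\zeta)+\delta S$. Fix $\kappa$ first, and then take $\alpha$ small. By (15),
$$\begin{aligned}\mathcal N\bar u&\ge2(g-1)|\varphi'|-\big(1-g^2(1-S)\big)|\varphi''|-(K|\varphi'|-2\beta)\delta S-C\alpha S\\&\ge(\tfrac12-K\delta)S|\varphi'|+(2\beta\delta-C\alpha)S\ \ge\ 0.\end{aligned}$$

We also have $\bar u\ge\varphi(\zeta_i)$ for each $i$. Indeed, $\zeta_i-\zeta\ge(1-w_i)/\alpha\ge S/(4\alpha)$ and $g-1\le C_1S$. So $g\zeta\le\zeta_i$ when $\zeta\le1/(4C_1\alpha)$. For larger $\zeta$, exponential decay gives $\varphi(\zeta)-\varphi(g\zeta)\le\delta S$, while $\varphi(\zeta_i)\le\varphi(\zeta)$.

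Solve (1) starting from the subsolution $\max_i\varphi(\zeta_i)$ at times tending to $-\infty$. The limit is an entire solution with $u_t\ge0$ and
$$\max_i\varphi(\zeta_i)\le u\le\bar u.$$
As $t\to-\infty$ it decreases to a steady state bounded by $\delta<\theta$, which must be $0$. So $u\in\mathcal E$ by Proposition 1.

The two bounds give $H\asymp\sum m_ie^{-p_i\cdot x}$. For $x=-rp$ with $p$ near $p_i$, we have $w_i\to1$ and $S\to0$ uniformly as $r\to\infty$. So $H(-rp)\sim m_ie^{rp\cdot p_i}$ there. Laplace's method in (3) gives $\mu_u=\sum m_i\delta_{p_i}$.

These measures are dense in $\mathcal M$. This completes the proof of Proposition 7, and hence of Theorem 2. ∎
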